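# Izumi's subfactors exist exactly for the cyclic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Izumi attached to each abelian group $G$ of odd order a system of polynomial equations whose Hermitian solutions give subfactors. The group $\mathbb Z/3$ gives the Haagerup subfactor. We prove that a Hermitian solution exists if and only if $G$ is cyclic. For cyclic $G$ we show that every complex solution of positive dimension is Hermitian. For non-cyclic $G$ we show that there is no complex solution at all. The second result uses a general theorem, also proved here: in any ribbon fusion category, the eigenvalues of braids are algebraic units.

## 1. Introduction

Throughout, $G$ is an abelian group of odd order $\nu\ge3$, and
$$\mu=\nu^2+4,\qquad \delta=\tfrac12(\nu+\sqrt\mu).$$
Thus $\delta^2=\nu\delta+1$ and $1+\delta^2=\delta\sqrt\mu$. We write $[P]$ for the indicator of a statement $P$. An *HI-matrix* is a complex matrix $A=(A_{g,h})_{g,h\in G}$ satisfying
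$$A_{g,h}=A_{-h,g-h}=A_{h-g,-g},\tag{1}$$
$$\sum_m A_{g+m,h}A_{h,m}=[g=0]-[h=0]/\delta,\tag{2}$$
$$\sum_m A_{m,g+h}A_{g,m+k}A_{h,m+l}=A_{g+l,k}A_{h+k,l}-[g=h=0]/\delta.\tag{3}$$
It is *of Q-type* if in addition
$$A_{g,0}=[g=0]-1/(\delta-1).\tag{4}$$
Let $\mathcal A(G)$ be the set of Hermitian HI-matrices of Q-type. Izumi [Iz1, §7] showed that each element of $\mathcal A(G)$ gives a subfactor of index $\delta+1$ whose principal graph is a star with $\nu$ arms of length 3. These are the *subfactors of Izumi type $G$*.

### Previous results

- Izumi [Iz1] found the solutions for $\mathbb Z/3$ and $\mathbb Z/5$.
- Evans and Gannon [EG1, Theorem 5] determined $\mathcal A(\mathbb Z/7)$ and $\mathcal A(\mathbb Z/9)$ and showed that $\mathcal A((\mathbb Z/3)^2)$ is empty. They conjectured existence, with prescribed modular data, for all cyclic groups. They also asked whether any non-cyclic group occurs.
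- Huang [Hu] and, independently, Gannon, Schopieray and Yadav [GSY, Theorem A(1)] constructed an HI-matrix of Q-type for every cyclic $G$. It is a Galois conjugate of a double-sine solution of the equations with $-\delta^{-1}$ in place of $\delta$. The construction does not show that it is Hermitian. Radchenko and Wheeler [RW] gave a related construction of non-unitary near-group categories.
- The authors of [GSY] verified unitarity for their solutions with $\nu\le43$ and stated the expectation that it holds for all cyclic groups [GSY, §1.3]. They also proved that the modular data is governed by a metric group of order $\mu$, and that HI-matrices are integral above 2.

To my knowledge, the subfactors were known for only finitely many groups, and no infinite family of groups had been excluded.

### New results

**Theorem 1.**

(a) *If $G$ is cyclic, every HI-matrix for $G$, of Q-type or not, is Hermitian.*

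(b) *If $G$ admits an HI-matrix of Q-type, Hermitian or not, then $G$ is cyclic.*

(c) *Consequently $\mathcal A(G)\neq\emptyset$ if and only if $G$ is cyclic. In particular, a subfactor of Izumi type $\mathbb Z/\nu$ exists for every odd $\nu\geq 3$.*

**Corollary 2.** *If $\nu^2+4$ is squarefree, each of the modular data $\mathcal D^{0,P}\mathrm{Hg}_\nu$ of [EG1] is realised by the double of a subfactor of Izumi type $\mathbb Z/\nu$. For every $G$ and every $A\in\mathcal A(G)$, the modular data satisfies $T^{\mu\nu}=I$.*

This proves Conjecture 1 of [EG1], except for the identification of the modular data when $\mu$ is not squarefree. We do not treat that case.

**Theorem 3.** *Let $X$ be an object of a ribbon fusion category over $\mathbb C$. The eigenvalues of any braid acting on $X^{\otimes n}$ are algebraic units.*

We use two deep external results: Godfard's Hodge structures on conformal blocks, and the theory of harmonic maps to buildings begun by Gromov and Schoen. Both are stated in §2. Part (c) also uses the existence theorem of [Hu, GSY]. The proofs involve no computer calculation.

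## 2. Two facts about braid representations

Let $\mathcal B$ be a ribbon fusion category over $\mathbb C$. Its dimensions are real, and its twists are roots of unity by Vafa's theorem. Pure braids act on $\operatorname{Hom}(Y,X_1\otimes\cdots\otimes X_n)$. This defines a local system $V_Y(X_1,\dots,X_n)$ on the space of $n$ distinct ordered points of $\mathbb C$.

**Godfard's theorem** [Go1, Go2]. *For simple $Y,X_1,\dots,X_n$, these local systems carry polarisable complex variations of Hodge structure, compatibly with permutations of the points. In particular they are semisimple.*

Averaging a polarisation over the colour-preserving permutations gives the following consequence.

**(G)** The group of colour-preserving braids preserves a nondegenerate Hermitian form on $\operatorname{Hom}(Y,X_1\otimes\cdots\otimes X_n)$.

### 2.1. Conjugate duality

For a $\mathbb C$-linear monoidal category $\mathcal E$, let $\mathcal E^\dagger$ have the same objects and tensor product, with
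$$\operatorname{Hom}_{\mathcal E^\dagger}(X,Y)=\overline{\operatorname{Hom}_{\mathcal E}(Y,X)}.$$
Its associator is given by the inverse of that of $\mathcal E$, and likewise for the braiding and twist if present.

The forms in (G) are not asserted to be compatible with tensor products. We get around this by invariant theory. The idea of separating gauge classes by polynomial invariants appears in Hagge and Titsworth [HT].

**Proposition 4.** *If $\mathcal B$ is modular, there is a braided equivalence $\Phi:\mathcal B\to\mathcal B^\dagger$ with $\Phi(X)\cong X$ for all $X$.*

*Proof. Step 1: the two categories have the same coloured link invariants.* Up to framing, a coloured link is the closure of a colour-preserving braid $\beta$. Its invariant is
$$\sum_Y\dim(Y)\operatorname{tr}\big(\beta\mid \operatorname{Hom}(Y,X_1\otimes\cdots\otimes X_n)\big).$$
Passing to $\mathcal B^\dagger$ leaves dimensions and twists unchanged and replaces each representation by its conjugate dual. By (G), the traces are unchanged.

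*Step 2: gauge orbits are closed.* Choose bases of the spaces $H_{ab}^c=\operatorname{Hom}(c,a\otimes b)$ for simple $a,b,c$. The associator matrices, the braiding matrices and their inverses then form a point of an affine space. The reductive group $\prod GL(H_{ab}^c)$ acts on this space. We must show that the points of $\mathcal B$ and $\mathcal B^\dagger$ lie in one orbit.

A point in the closure of either orbit satisfies the pentagon and hexagon equations. It is also rigid. Indeed, rigidity means that for each simple $a$, the entries of the associator $(a\otimes a^*)\otimes a\to a\otimes(a^*\otimes a)$ and of its inverse with both intermediate objects $1$ are nonzero. The product of these two entries is gauge invariant, so it stays nonzero on the closure. Thus every point of the closure is a braided fusion category.

The gauge transformations $(t_at_bt_c^{-1})$ act trivially. Modulo these, the stabiliser of a fusion category embeds in its set of isomorphism classes of tensor autoequivalences. That set is finite by Ocneanu rigidity [ENO, Theorem 2.31]. So all orbits in the closure have the same dimension. Boundary orbits would have smaller dimension, so both of our orbits are closed.

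*Step 3: invariant polynomials agree on the two points.* By the first fundamental theorem of invariant theory, the invariants are spanned by complete contractions of the structure tensors. Up to dimension factors, each entry of a structure tensor is the value of a ribbon graph. Its vertices are labelled by basis vectors $e_i\in H_{ab}^c$ and dual basis vectors $e^i\in\operatorname{Hom}(a\otimes b,c)$. A complete contraction is obtained from a disjoint union of such graphs by pairing each vertex $e_i$ with a vertex $e^i$ and summing over $i$.

Bring each pair of vertices together by an isotopy. After bending legs, $\sum_ie_i\otimes e^i$ becomes $\dim(c)$ times the projection of $a\otimes b\otimes c^*$ onto its $1$-isotypic part. By modularity, this projection equals
$$(\dim\mathcal B)^{-1}\sum_x\dim(x)\cdot(\text{a loop coloured }x\text{ around the three strands}).$$
Hence each contraction is a linear combination of link invariants, with coefficients depending only on the dimensions. By Step 1 it takes the same value at both points.

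Invariant polynomials separate closed orbits, so the two orbits coincide. ∎

### 2.2. Proof of Theorem 3

Fix a prime $p$ and a field isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$. Let $\mathcal O\subset\mathbb C$ be the resulting valuation ring. A number lying in every such $\mathcal O$ is an algebraic integer, and every braid has a pure power. So it suffices to show that each $V_Y(X_1,\dots,X_n)$ has $p$-adically bounded monodromy. The finitely many structure constants of $\mathcal B$ lie in a finite extension $K$ of $\mathbb Q_p$, and we regard the local systems as defined over $K$.

We use the following theory; see [GS], [Ey, §3.3], [DM] and [BBT, §10]. Let $V$ be a semisimple $K$-local system of rank $r$ on a smooth connected complex projective variety $W$. Then $V$ has a pluriharmonic norm. On a dense open set, this norm has local orthogonal bases $v_1,\dots,v_r$ of flat sections, and the forms $\lambda_j=\partial\log\|v_j\|$ are holomorphic. Their power sums extend to global sections
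$$P_k(V)=\sum_j\lambda_j^k\in H^0(W,\operatorname{Sym}^k\Omega^1_W),\qquad k\ge1.$$
These have three properties.

- **(H1)** $P_k(V)$ depends only on the isomorphism class of $V$. If $f:W'\to W$ is a morphism of such varieties and $f^*V$ is semisimple, then $P_k(f^*V)=f^*P_k(V)$. (For pull-backs see [BBT, Proposition 10.37].)
- **(H2)** $P_k(V\oplus V')=P_k(V)+P_k(V')$.
- **(H3)** If all $\lambda_j$ vanish, the norm is flat, so the monodromy is bounded.

We show that compatibility with fusion forces the $\lambda_j$ to vanish.

*Step 1: passage to configuration space.* Let $M$ be the space of distinct points $(z,x_1,\dots,x_n)$ of $\mathbb C$, and let $V=V_Y(X_0,X_1,\dots,X_n)$. Let $\overline M$ be the usual normal crossing compactification. It is obtained from $(\mathbb P^1)^{n+1}$ by blowing up the loci where a set of points coincide, or coincide at $\infty$.

The monodromy around a boundary divisor is a full twist on a set of strands, possibly multiplied by the inverse of the central full twist. It has finite order by Vafa's theorem. So all local monodromy groups at the boundary are finite.

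By Selberg's lemma, there is a finite étale Galois cover $M'\to M$ on which the monodromy group of $V$ is torsion-free. Normalise $\overline M$ in $M'$ and resolve the singularities to obtain $W$. The local monodromies on $W$ are trivial, so $V$ extends to a semisimple local system on $W$.

Any two smooth compactified covers over which $V$ extends are dominated by a third. By (H1), the sections $P_k$ therefore descend to an algebraic section $P_k(V)$ on $M$ that is independent of all choices. It is invariant under the affine group of $\mathbb C$, since that group is connected and so preserves $V$ up to isomorphism.

*Step 2: a polynomial.* Fix $Y$, $X_0$ and $k$. Let $f(X_1,\dots,X_n)$ be the coefficient of $dz^k$ in $P_k(V)$. It is a regular function on $M$.

Near a general point of a divisor $x_i=x_j$ or $x_i=\infty$, the map $W\to\overline M$ extracts a root of $x_i-x_j$ or of $1/x_i$. The vector field $\partial/\partial z$ lifts holomorphically there. So $f$ has no pole along these divisors.

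In the coordinates $z$ and $w_i=1/(x_i-z)$, the space $M$ is the complement in $\mathbb C^{n+1}$ of exactly these divisors. Hence $f$ is a polynomial in $z,w_1,\dots,w_n$. By affine invariance it is independent of $z$ and homogeneous of degree $k$.

By (H2), $f$ is additive in each $X_i$. It is also invariant under simultaneous permutations of the $X_i$ and the $w_i$. Moreover
$$f(X_1,X_2,X_3,\dots)(w_1,w_1,w_3,\dots)=f(X_1\otimes X_2,X_3,\dots)(w_1,w_3,\dots).\tag{5}$$
To see this, consider the stratum where $x_1=x_2$ is the only collision. The fundamental group of a punctured neighbourhood of it is the product of $\mathbb Z$ and the pure braid group of the stratum. The second factor acts by doubling a strand. So the extension of $V$, restricted to a divisor of $W$ above the stratum, agrees on a finite étale cover of the stratum with $V_Y(X_0,X_1\otimes X_2,X_3,\dots)$. Now (H1) gives (5).

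*Step 3: vanishing.* Extend $f$ multilinearly to the complexified Grothendieck ring. The element
$$R=\operatorname{FPdim}(\mathcal B)^{-1}\sum_{X\text{ simple}}\operatorname{FPdim}(X)\,X$$
satisfies $R^2=R$. So $f_n=f(R,\dots,R)$ is a symmetric homogeneous polynomial of degree $k$ in $n$ variables, and
$$f_{n+1}(w_1,w_1,w_2,\dots,w_n)=f_n(w_1,\dots,w_n).$$

Put $N=n+k$, and evaluate $f_N$ at the point where $w_i$ is repeated $m_i$ times, with $\sum m_i=N$. Writing $f_N$ in power sums shows that the result is a polynomial of degree at most $k$ in $(m_1,\dots,m_n)$. It equals $f_n(w)$ whenever all $m_i$ are positive integers. These points form a simplex grid of order $k$, which determines a polynomial of degree at most $k$ on the hyperplane $\sum m_i=N$. So the polynomial is constant on that hyperplane.

Taking $m_i=N$ and the other multiplicities zero gives $f_n(w)=f_1(w_i)$ for every $i$. The case $n=2$ shows that $f_1$ is constant, hence zero. Thus all $f_n$ vanish.

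At a general point of $M$, this says that for all $k\geq1$,
$$\sum_{X_1,\dots,X_n\text{ simple}}\ \prod_i\operatorname{FPdim}(X_i)\ \sum_j\lambda_j(\partial/\partial z)^k=0,$$
where the $\lambda_j$ belong to $V_Y(X_0,\dots,X_n)$. The weights are positive, so a Vandermonde determinant shows that every $\lambda_j(\partial/\partial z)$ is zero. Any of the points can play the role of $z$, so all $\lambda_j$ vanish. By (H3) the monodromy is bounded on a subgroup of finite index, and hence bounded. ∎

## 3. The category of an HI-matrix

Equations (1) and (3) are equivalent to the equations of [EG2] with $\omega=1$ [GSY, §2.1]. An HI-matrix therefore defines a spherical fusion category $\mathcal C=\mathcal C(A)$, as follows [EG2, Theorems 1–2; GSY, §2.2].

Take the Leavitt algebra with generators $s,t_g,s',t'_g$ ($g\in G$). The relations are $x'y=[x=y]$ for $x,y\in\{s\}\cup\{t_g\}$, and $ss'+\sum t_gt_g'=1$. Let $\alpha_g$ be the automorphism that fixes $s,s'$ and sends $t_h\mapsto t_{h+2g}$, $t'_h\mapsto t'_{h+2g}$. Define an endomorphism $\rho$ by
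$$\begin{aligned}
\rho(s)&=\delta^{-1}s+\delta^{-1/2}\textstyle\sum_g t_gt_g,\qquad
\rho(s')=\delta^{-1}s'+\delta^{-1/2}\sum_g t'_gt'_g,\\
\rho(t_g)&=\delta^{-1/2}st'_{-g}+t_{-g}ss'+\textstyle\sum_{h,k}A_{h+g,k+g}\,t_ht_{g+h+k}t'_k,\\
\rho(t'_g)&=\delta^{-1/2}t_{-g}s'+ss't'_{-g}+\textstyle\sum_{h,k}A_{k+g,h+g}\,t_kt'_{g+h+k}t'_h.
\end{aligned}\tag{6}$$
Morphisms are intertwiners. The tensor product is composition, with $1_\beta\otimes x=\beta(x)$ and $x\otimes1=x$.

The simple objects are the $\alpha_g$, of dimension 1, and the $\rho_g=\alpha_g\rho=\rho\alpha_{-g}$, of dimension $\delta$. Put $\sigma=\bigoplus_g\rho_g$. The maps $s:1\to\rho^2$ and $t_g:\rho_g\to\rho^2$ identify $\rho^2$ with $1\oplus\sigma$. Each $\rho_g$ is self-dual through
$$\mathrm{ev}=\delta^{1/2}s',\qquad\mathrm{coev}=\delta^{1/2}s.$$
Summing over $g$ gives $\mathrm{ev}_\sigma$ and $\mathrm{coev}_\sigma$.

### The centre

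Let $\mathcal Z$ be the Drinfeld centre of $\mathcal C$, a modular category. Write $F:\mathcal Z\to\mathcal C$ for the forgetful functor and $e_Z(X):F(Z)\otimes X\to X\otimes F(Z)$ for the half-braidings. The simple objects of $\mathcal Z$ and the relevant entries of its $S$-matrix are known [Iz1, §8; EG2, §6]:

| $Z$ | $1$ | $b$ | $\mathfrak a_\chi$ | $\mathfrak c_{h,\chi}$ | $\mathfrak d_l$ |
|---|---|---|---|---|---|
| $F(Z)$ | $1$ | $1\oplus\sigma$ | $1\oplus1\oplus\sigma$ | $\alpha_h\oplus\alpha_{-h}\oplus\sigma$ | $\sigma$ |
| $\ell_Z=S_{b,Z}/S_{1,Z}$ | $\delta^2$ | $\delta^{-2}$ | $1$ | $1$ | $-1$ |

The $\mathfrak a_\chi$ are indexed by the nontrivial characters of $G$ up to inversion. The $\mathfrak c_{h,\chi}$ are indexed by $(G\setminus0)\times\widehat G$ up to inversion.

We have $\dim b=\delta^2$, $b^*\cong b$, and $S_{1,Z}=\dim Z/(\nu(1+\delta^2))$. Since $\sum_ZS_{1,Z}^2\ell_Z=0$, Verlinde's formula gives
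$$\dim\operatorname{Hom}(b\otimes b,b)=\sum_ZS_{1,Z}^2(\ell_Z^3-\ell_Z)=\frac{(\delta^3-\delta^{-1})^2}{\nu^2(1+\delta^2)^2}=1.\tag{7}$$

### Two algebras in the centre

We use standard facts about étale algebras [DMNO, Lemma 3.5 and the proof of Theorem 4.10].

Let $L$ be the image of $1$ under the right adjoint of $F$. It is a connected étale algebra with underlying object $1\oplus b\oplus\bigoplus2\mathfrak a_\chi$. There is an equivalence $\mathcal Z_L\simeq\mathcal C$ that identifies the free module functor with $F$, compatibly with half-braidings. The counit $\varepsilon:F(L)\to1$ is an algebra map. The actions
$$r_X=(1\otimes\varepsilon)\,e_L(X):F(L)\otimes X\to X$$
identify $F(L)$ with the algebra $\bigoplus_{X\text{ simple}}X\otimes X^*$.

The functor $F$ factors through the relative centre $\mathcal N$, whose objects are objects of $\mathcal C$ with a half-braiding against the $\alpha_g$. Let $Q$ be the image of $1$ under the right adjoint of $\mathcal Z\to\mathcal N$. Then:

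- $Q$ is a connected étale subalgebra of $L$ of dimension $\dim\mathcal C/\nu=1+\delta^2$. Hence $Q=1\oplus b$.
- $\mathcal Z_Q\simeq\mathcal N$, and $L$ corresponds to the regular algebra of $\operatorname{Rep}(G)\subset\mathcal N$. So $L$ is a group algebra whose homogeneous components are $\nu$ distinct invertible $Q$-modules, indexed by $\widehat G$.
- $\varepsilon:F(Q)\to1$ is a morphism of $\mathcal N$. Hence $r_{X\otimes\alpha_g}=r_X\otimes1$ on $F(Q)$.

Let $\kappa:b\otimes b\to1$ and $v:b\otimes b\to b$ be the components of the multiplication of $Q$. The pairing $\kappa$ is nondegenerate because $Q$ is connected étale. Let $\kappa^\vee:1\to b\otimes b$ be its copairing, and put $v^\vee=(1\otimes v)(\kappa^\vee\otimes1)$.

**Lemma 5.**

(i) *$\kappa\kappa^\vee=\delta^2$ and $vv^\vee=(\delta^2-1)1_b$.*

(ii) *On $\sigma\otimes\sigma\subset F(b)\otimes F(b)$ we have $F(\kappa)=\mu^{-1/2}\mathrm{ev}_\sigma$.*

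(iii) *On $\rho_g\otimes\rho_h\subset F(b)\otimes\rho_h$, the action $r_{\rho_h}$ equals $t'_g$.*

*Here the embedding $\sigma\subset F(b)$ is the one fixed in the proof.*

*Proof.* On $F(Q)$, all the $r_X$ are determined by $r_1$ and $r_\rho$. So the algebra map $F(Q)\to1\oplus\rho\otimes\rho^*$ is injective, and it is bijective by dimension. Identify $F(Q)=1\oplus\rho^2$. The second summand has multiplication $1\otimes\mathrm{ev}\otimes1$ and acts on $\rho$ by $1\otimes\mathrm{ev}$. Embed $\sigma$ in it by the $t_g$. The image lies in $F(b)$.

Then $r_\rho$ restricted to $\rho_g\otimes\rho$ is $\delta^{1/2}\rho(s')t_g=t_g'$. Since $\rho_h=\rho\otimes\alpha_{-h}$, this proves (iii).

Let $\tau:Q\to1$ be the projection. As $\operatorname{Hom}(Q,1)$ is one-dimensional, the partial trace of the multiplication is $(1+\delta^2)\tau$. Computing this trace in $\mathcal C$ gives
$$F(\tau)=(1+\delta^2)^{-1}(1\oplus\delta\,\mathrm{ev}).$$
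On $\rho_g\otimes\rho_g$, the map $\mathrm{ev}(1\otimes\mathrm{ev}\otimes1)$ equals $\delta^{1/2}s't_g'\rho(t_{-g})=\mathrm{ev}$. Since $\delta/(1+\delta^2)=\mu^{-1/2}$, this proves (ii).

Let $m$ be the multiplication of $Q$ and $\Delta$ its Frobenius comultiplication with counit $\tau$. Since $Q$ is connected, $m\Delta$ is a scalar. On the first summand of $F(Q)$ this scalar is $1+\delta^2$. On the summands $1$ and $b$ of $Q$ it is $1+\kappa\kappa^\vee$ and $2+vv^\vee$ respectively. This proves (i). ∎

## 4. Unitarity: proof of Theorem 1(a)

Let $G$ be cyclic and put $A^*_{g,h}=\overline{A_{h,g}}$. Consider the antilinear anti-automorphism $s\leftrightarrow s'$, $t_g\leftrightarrow t'_g$ of the Leavitt algebra. It shows that $\mathcal C^\dagger$ has the presentation (6) with $A^*$ in place of $A$.

The centre of $\mathcal C^\dagger$ is $\mathcal Z^\dagger$, with half-braidings given by the $e_Z(X)^{-1}$. So §3 applies to $\mathcal C^\dagger$. Write $F',Q',L'$ for its forgetful functor and its two algebras. Let $\Phi:\mathcal Z\to\mathcal Z^\dagger$ be as in Proposition 4.

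**Step 1: $\Phi(L)\cong L'$ as algebras.**

Choose an isomorphism $\Phi(b)\cong b$ that matches the pairings $\kappa$. By (7) the two maps $v$ are then proportional, and by Lemma 5(i) their ratio is $\pm1$. Changing the sign of the isomorphism if necessary, we identify $\Phi(Q)$ with $Q'$ as algebras.

Now $\Phi(L)$ and $L'$ are each a sum of $\nu$ distinct invertible $Q'$-modules. As an object, an invertible $Q'$-module has dimension $1+\delta^2=\dim\mathfrak a_\chi$. So in either algebra, every summand other than $Q'$ has underlying object some $\mathfrak a_\chi$, and each $\mathfrak a_\chi$ occurs twice.

An invertible module with underlying object $\mathfrak a_\chi$ is a summand of the free module $Q'\otimes\mathfrak a_\chi$. This free module lies over $F'(\mathfrak a_\chi)=1\oplus1\oplus\sigma$, so it has at most two invertible summands. Therefore $\Phi(L)$ and $L'$ have the same summands as $Q'$-modules. Their multiplications differ by a $\mathbb C^\times$-valued 2-cocycle on a cyclic group. Such a cocycle is a coboundary, so the algebras are isomorphic.

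**Step 2: an equivalence acting on $G$ by a sign.**

Passing to module categories gives a tensor equivalence $\Psi:\mathcal C\to\mathcal C^\dagger$ with $\Psi F\cong F'\Phi$, compatibly with half-braidings. Composing $\Psi$ with conjugation by $\alpha_k$ preserves this property and shifts $\rho_g$ to $\rho_{g+2k}$. So we may assume that $\Psi(\rho)\cong\rho$.

Write $\Psi(\alpha_h)\cong\alpha_{\psi(h)}$ with $\psi\in\operatorname{Aut}(G)$. Since $\Phi$ fixes $\mathfrak c_{h,\chi}$, we have $\psi(h)=\pm h$ for each $h$. A group is not the union of two proper subgroups, so $\psi=\pm\mathrm{id}$.

**Step 3: the sign is $+$.**

We use the corner of the tube algebra at $\rho$:
$$\mathcal T=\bigoplus_{X\text{ simple}}\mathcal T_X,\qquad\mathcal T_X=\operatorname{Hom}(X\otimes\rho,\rho\otimes X).$$
For every simple $Z\ne1$, the object $F(Z)$ contains $\rho$ exactly once. Let $u_Z(X):\rho\otimes X\to X\otimes\rho$ be the compression of $e_Z(X)$ to this summand. The standard theory of the tube algebra (see [Mü, §5]) gives three facts.

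- $\mathcal T$ is semisimple. Its irreducible representations are the characters $\chi_Z$ for $Z\ne1$, where $\chi_Z(x)=\delta^{-1}\operatorname{tr}(x\,u_Z(X))$ for $x\in\mathcal T_X$.
- $\mathcal T_X\mathcal T_{X'}$ has no component in $\mathcal T_1$ unless $X'\cong X^*$.
- $\sum_Z\dim(Z)\chi_Z$ vanishes on $\mathcal T_X$ for $X\ne1$.

Suppose that $\psi=-\mathrm{id}$. Take $X=\rho_g$ with $g\ne0$, and put $X'=\rho_{-g}\cong\Psi(X)$. Then $X'\not\cong X^*$.

The functor $\Psi$ gives an antilinear bijection
$$\operatorname{Hom}_{\mathcal C}(\rho\otimes X,X\otimes\rho)\to\operatorname{Hom}_{\mathcal C}(X'\otimes\rho,\rho\otimes X').$$
Because $\Phi(Z)\cong Z$, it sends $u_Z(X)$ to the compression of $e_Z(X')^{-1}$, for every $Z$. That compression is obtained from $u_Z(X')$ by bending the two self-dual $X'$-legs, which is a linear bijection independent of $Z$. So a single antilinear bijection sends $u_Z(X)$ to $u_Z(X')$ for all $Z$.

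The trace pairing is nondegenerate. Hence for each $x\in\mathcal T_X$ there is $x'\in\mathcal T_{X'}$ with $\chi_Z(x')=\overline{\chi_Z(x)}$ for all $Z$. Then
$$0=\sum_Z\dim(Z)\chi_Z(xx')=\sum_Z\dim(Z)\,|\chi_Z(x)|^2.$$
All dimensions are positive because $\delta>0$. So every $\chi_Z(x)$ vanishes, and $x=0$. But $\mathcal T_X\ne0$, since $X\otimes\rho$ and $\rho\otimes X$ both contain $\sigma$. This contradiction shows that $\psi=\mathrm{id}$.

**Step 4: $A=A^*$.**

Since $H^2(G,\mathbb C^\times)=0$, we can choose isomorphisms $\Psi(\alpha_g)\cong\alpha_g$ compatible with $\alpha_g\alpha_h=\alpha_{g+h}$. Fix also an isomorphism $\Psi(\rho)\cong\rho$. Then $\Psi$ sends the identity map $\alpha_g\rho\to\rho\alpha_{-g}$ to a scalar $\xi(g)$, and $\xi$ is a character. Rescaling the chosen isomorphisms by a character multiplies $\xi$ by the square of that character or of its inverse. As $\nu$ is odd, we can arrange that $\xi=1$. We may now treat $\Psi$ as a strict monoidal functor fixing all the objects $\alpha_g\rho^n$.

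We have $\Psi(t_0)=\lambda t_0$ for some $\lambda\neq0$. Since $t_{2g}=1_{\alpha_g}\otimes t_0\otimes1_{\alpha_{-g}}$, it follows that $\Psi(t_g)=\lambda t_g$ and $\Psi(t'_g)=\lambda^{-1}t'_g$ for all $g$. So $\Psi$ preserves the scalar endomorphism
$$t'_{h+k}\,t'_h\,\rho(t_0)\,t_k$$
of $\rho_k$. By (6), this scalar is $A_{h,k}$ in $\mathcal C$ and $A^*_{h,k}$ in $\mathcal C^\dagger$. Hence $A=A^*$. ∎

## 5. Integrality of HI-matrices

From now on $G$ need not be cyclic. Let $\mathcal O\subset\mathbb C$ be a valuation ring as in §2.2, for a prime $p\nmid\mu$. Then $\delta$ and $\sqrt\mu$ are units of $\mathcal O$.

**Proposition 6.** *For every HI-matrix $A$ and every $j\in G$, the eigenvalues of the circulant matrix $(A_{k-l,j})_{k,l}$ lie in $\mathcal O$.*

*Proof.* A *diagram* is a morphism between tensor powers of $b$ built by composition and tensor product from the braiding, its inverse, $\kappa$, $\kappa^\vee$ and $v$. We have $\kappa\kappa^\vee=\dim b$, and $\kappa(v\otimes1)=\kappa(1\otimes v)$ by associativity. So diagrams are represented by trivalent ribbon graphs with unoriented edges.

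*Step 1: closed diagrams have values in $\mathcal O$.* A closed diagram without vertices is a framed link. Its value lies in $\mathcal O$ by Theorem 3 and the braid closure formula of §2.1, since dimensions are algebraic integers.

Let $\Lambda\in\operatorname{End}(b\otimes b)$ be given by a $b$-loop around both strands. It acts on the $Z$-isotypic part by $\ell_Z$. By (7) and Lemma 5(i), the isotypic projections for $1$ and $b$ are $\delta^{-2}\kappa^\vee\kappa$ and $(\delta^2-1)^{-1}v^\vee v$. All other $\ell_Z$ are $\pm1$. Therefore
$$\Lambda^2-1=(\delta^2-\delta^{-2})\,\kappa^\vee\kappa-\delta^{-3}\sqrt\mu\;v^\vee v.$$
So $v^\vee v$ is an $\mathcal O$-linear combination of tangles.

A closed trivalent graph with a vertex has an edge joining two distinct vertices. After an isotopy, a neighbourhood of that edge is $v^\vee v$. Replacing it by tangles removes two vertices, and the claim follows by induction.

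*Step 2: adjoining the counit.* Let $\pi:F(b)\to1$ be the restriction of $\varepsilon$. Let $\mathcal P$ be the class of morphisms of $\mathcal C$ generated by $\pi$ and the images of diagrams, under composition, tensor product and $\mathcal O$-linear combination. We claim that $\mathcal P\cap\operatorname{End}(1)=\mathcal O$.

Naturality of the half-braiding gives $\pi\otimes1=(1\otimes\pi)\,e_b(F(b))^{-1}$. So every occurrence of $\pi$ can be moved to the right and applied last. A scalar in $\mathcal P$ is thus a combination of terms $\pi^{\otimes k}F(D)$, with $D:1\to b^{\otimes k}$ a diagram.

Since $\varepsilon$ is an algebra map,
$$\pi\otimes\pi=F(\kappa)+\pi F(v).$$
This reduces us to $k\le1$. The terms with $k=1$ vanish because $\operatorname{Hom}(1,b)=0$. Those with $k=0$ lie in $\mathcal O$ by Step 1. This proves the claim.

*Step 3: an operator in $\mathcal P$.* The map $\iota=\delta^{-2}(\pi\otimes1)F(\kappa^\vee)$ satisfies $\pi\iota=1$. So the projection $1-\iota\pi$ of $F(b)$ onto $\sigma$ lies in $\mathcal P$. We regard morphisms between powers of $\sigma$ as morphisms between powers of $F(b)$, extended by zero.

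By Lemma 5(ii), $\mathrm{ev}_\sigma$ and $\mathrm{coev}_\sigma$ lie in $\mathcal P$. So does the action $r:\sigma\otimes\sigma\to\sigma$, which is a compression of $(1\otimes\pi)e_b(F(b))$. Hence $\mathcal P$ contains
$$w=(1\otimes r)(\mathrm{coev}_\sigma\otimes1):\sigma\to\sigma\otimes\sigma,\qquad
\Omega=(1\otimes r)(w\otimes1)\in\operatorname{End}(\sigma\otimes\sigma).$$

Closing the strands with $\mathrm{ev}_\sigma$ and $\mathrm{coev}_\sigma$ shows that the spherical trace $\operatorname{tr}\Omega^k$ lies in $\mathcal O$ for all $k\geq 0$. We have $\operatorname{tr}\Omega^k=\sum_\lambda n_\lambda\lambda^k$, summed over the distinct eigenvalues of $\Omega$. Each $n_\lambda$ is a nonempty sum of positive dimensions, so it is nonzero. Inverting a Vandermonde matrix shows that each sequence $(\lambda^k)_k$ is $p$-adically bounded. So all eigenvalues of $\Omega$ lie in $\mathcal O$.

*Step 4: computing $\Omega$.* By Lemma 5(iii) and (6), the only nonzero components of $w$ are
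$$\delta^{1/2}\rho(t'_{-k})s=t_k:\ \rho_l\to\rho_k\otimes\rho_l.$$
So $\Omega$ preserves $\sigma\otimes\rho$. Its component $\rho_l\otimes\rho\to\rho_k\otimes\rho$ is
$$\rho_k(t'_l)t_k=\rho(t'_{l-2k})t_k=[k=l]\,ss'+\sum_mA_{m+l-2k,\,l-k}\,t_mt'_{m+l-k}.$$
The space $\operatorname{Hom}(\rho_j,\rho_l\otimes\rho)$ is spanned by $t_{j+l}$. The component above sends this vector to
$$A_{j+l-k,\,l-k}\,t_{j+k}=A_{k-l,\,j}\,t_{j+k}.$$
Thus $\Omega$ acts on $\operatorname{Hom}(\rho_j,\sigma\otimes\rho)$ by the stated circulant matrix. ∎

For $g\ne0$ put $D_g=\det(A_{g,k-l})_{k,l}$. By (2), $D_g^{-1}=\det(A_{k-l,g})$. By (1), $D_g=\pm\det(A_{k-l,-g})$. So Proposition 6 gives
$$D_g\in\mathcal O^\times\qquad(g\neq0).\tag{8}$$

To pass from determinants to entries we use the Q-type condition. The next lemma is a version, without the Hermitian hypothesis, of observations of Izumi [Iz1, Lemma 7.3; Iz2]. Put
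$$c=\frac{\delta^{1/2}}{\delta-1},\qquad\theta=-\delta^{-1/2}.$$

**Lemma 7.** *If $G$ has an HI-matrix of Q-type, then it has one of the form*
$$A_{g,h}=c\,\varphi(-g)\varphi(g-h)\varphi(h)-\frac{\theta}{c}\,[g=h=0],\tag{9}$$
*where $\varphi(0)=\theta$ and $\varphi(g)\varphi(-g)=1$ for $g\ne0$.*

*Proof.* Put $A(x,y,z)=A_{y-x,z-x}$. This is cyclically symmetric by (1). Take $h=-g\ne0$ in (3), and use (4), (1) and (2) to evaluate the left side. The result is
$$A(x,y,z)A(x,w,y)-\frac{[z=w]}{\delta-1}=A(x,w,z)A(y,z,w)\qquad(x\ne y).$$
The case $z=w\notin\{x,y\}$ gives $A(x,y,z)A(x,z,y)=c^2$.

Define $B=A/c$ on triples of distinct elements, and $B=1$ on all other triples. Then $B$ is multiplicatively alternating and translation invariant. It is a homogeneous 2-cocycle: for four distinct points this is the displayed identity, and otherwise it follows from alternation.

As $\nu$ is odd, every class in $H^2(G,\mathbb C^\times)$ contains an alternating bicharacter $\omega$. So
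$$B(x,y,z)=\omega(y-x,z-x)\,\frac{\varphi(x-y)\varphi(y-z)}{\varphi(x-z)}$$
for some $\varphi:G\to\mathbb C^\times$. The degenerate triples give $\varphi(0)=1$ and $\varphi(g)\varphi(-g)=1$.

Dividing $A_{g,h}$ by $\omega(g,h)$ preserves (1) and (4). It divides every term of (2) by $\omega(g,h)$ and every term of (3) by $\omega(g,k)\omega(h,l)$; these factors equal 1 whenever the indicator terms are nonzero. So we may assume that $\omega=1$.

Finally, redefine $\varphi(0)=\theta$. Then (9) agrees with (4), because $c\theta=-1/(\delta-1)$ and $c\theta^3-\theta/c=1-1/(\delta-1)$. ∎

**Lemma 8.** *Let $A$ be an HI-matrix of the form (9). If $g$, $h$ and $n=g+h$ are nonzero, then*
$$(A_{g,n}/c)^2=-D_gD_h/D_n.$$

*Proof.* Put $\gamma=A_{g,n}/c=\varphi(-g)\varphi(-h)\varphi(n)$. We compute the determinant of the matrix $M_{k,l}=A_{g+l,k}A_{h+k,l}$ in two ways.

By (3), $M$ is the product of $(A_{g,m+k})_{k,m}$, $\operatorname{diag}(A_{m,n})$ and $(A_{h,m+l})_{m,l}$. The outer determinants are $D_g$ and $D_h$ up to the same sign. Since $\prod_m\varphi(m)=\theta$,
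$$\det M=D_gD_h\,(c\varphi(n))^\nu\theta^2.$$

Next let $M^0$ be the matrix obtained from $M$ by omitting the last term of (9). Then
$$M^0_{k,l}=c\varphi(n)\,u_k\,A_{n,h+k-l}\,w_l,\qquad u_k=\varphi(k)\varphi(-h-k),\quad w_l=\varphi(l)\varphi(-g-l).$$
Translation by $h$ is an even permutation of $G$, so $\det M^0=(c\varphi(n))^\nu\theta^4D_n$. By (2),
$$\big((M^0)^{-1}\big)_{l,k}=\frac{A_{h+k-l,n}}{c\varphi(n)u_kw_l}=\frac{\varphi(l-k-h)\varphi(k-l-g)}{u_kw_l}.$$

The matrix $M-M^0$ has just two nonzero entries. They are at $(k,l)=(0,-g)$ and $(-h,0)$, and both equal $-\theta\gamma$. For $k\in\{0,-h\}$ and $l\in\{-g,0\}$ we have $u_kw_l=\theta^2\varphi(-g)\varphi(-h)$. The matrix determinant lemma now gives
$$\frac{\det M}{\det M^0}=\det\left(I-\theta\gamma\begin{pmatrix}(\theta\gamma)^{-1}&\theta^{-2}\\ \theta^{-2}&(\theta\gamma)^{-1}\end{pmatrix}\right)=-\frac{\gamma^2}{\theta^2}.$$
Comparing the two expressions for $\det M$ proves the lemma. ∎

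## 6. Cyclicity: proof of Theorem 1(b)

Suppose that $G$ is not cyclic and has an HI-matrix $A$ of Q-type. We take $A$ in the form (9). There are an odd prime $p\mid\nu$ and linearly independent homomorphisms $\lambda_1,\lambda_2:G\to\mathbb F_p$. The alternating form
$$\langle g,h\rangle=\lambda_1(g)\lambda_2(h)-\lambda_2(g)\lambda_1(h)$$
is nonzero.

The prime $p$ does not divide $\mu$. The irreducible polynomial $x^2-\nu x-1$ has roots $\pm1$ modulo $p$. So we can choose $\mathcal O$ such that $\delta$ reduces to $-1$ in the residue field $\mathbb F$. Then $c$ and $\delta-1$ are units. By (8), Lemma 8 and (4), every $A_{g,h}$ with $(g,h)\ne(0,0)$ is a unit. We reduce these entries to $\mathbb F$.

Consider the group algebra $\mathbb F[G]$, with basis $X^m$ ($m\in G$). It has commuting derivations $\partial_1,\partial_2$ given by $\partial_iX^m=\lambda_i(m)X^m$. For $g\in G$ put
$$\nabla_g=\lambda_1(g)\partial_2-\lambda_2(g)\partial_1,\qquad\text{so that}\qquad\nabla_gX^m=\langle g,m\rangle X^m.$$
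Every unit $a$ of $\mathbb F[G]$ satisfies $\partial_1(a^{-1}\partial_2a)=\partial_2(a^{-1}\partial_1a)$. Comparing coefficients of $X^g$ shows that the coefficient of $X^g$ in $a^{-1}\nabla_ga$ is zero.

For $h\ne0$, equation (2) says that $a_h=\sum_mA_{m,h}X^m$ is a unit, with inverse $\sum_mA_{h,m}X^{-m}$. Therefore
$$\sum_m\langle g,m\rangle A_{m+g,h}A_{h,m}=0\qquad(h\ne0).\tag{10}$$

For $g,h\ne0$, formula (9) gives
$$A_{m+g,h}A_{h,m}=c^2\varphi(m)\varphi(-m-g)\varphi(h-m)\varphi(m+g-h).$$
This expression is unchanged under $(g,h)\mapsto(-h,-g)$. So (10) for the pair $(-h,-g)$ reads
$$\sum_m\langle h,m\rangle A_{m+g,h}A_{h,m}=0\qquad(g,h\ne0).$$
Up to sign, the left side is the coefficient of $X^g$ in $a_h\nabla_h(a_h^{-1})$. Hence $a_h\nabla_h(a_h^{-1})$ is a scalar, which means that $a_h^{-1}$ is an eigenvector of $\nabla_h$.

Every coefficient of $a_h^{-1}$ is nonzero. So $\langle h,m\rangle$ is independent of $m$, and therefore zero. This holds for every $h\neq 0$, contradicting the fact that the form is nonzero. ∎

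## 7. Proofs of Theorem 1(c) and Corollary 2

For cyclic $G$, an HI-matrix of Q-type exists by [GSY, Theorem A(1)]; see also [Hu]. By Theorem 1(a) it lies in $\mathcal A(G)$. For non-cyclic $G$, the set $\mathcal A(G)$ is empty by Theorem 1(b). This proves Theorem 1(c).

For Corollary 2, let $A\in\mathcal A(G)$, so that $G$ is cyclic. By [GSY, Theorem A(2)], the modular data of $\mathcal Z$ has the form proposed by Evans and Gannon, for a metric group $(H,q)$ of order $\mu$. The $\mathfrak d_l$ are indexed by $(H\setminus0)/\pm$ and have twists $e^{2\pi iq(l)}$. Since $\mu$ is odd, these are $\mu$-th roots of unity. The remaining twists are $\nu$-th roots of unity, so $T^{\mu\nu}=I$.

If $\mu$ is squarefree, the same theorem gives $H=\mathbb Z/\mu$ and $q(l)=al^2/\mu$, with Jacobi symbol $\left(\frac a\mu\right)=-1$. As $a$ runs over these residues, the resulting modular data are exactly the $\mathcal D^{0,P}\mathrm{Hg}_\nu$ of [EG1, §§3.2–3.3].

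Given $k$ with $\left(\frac k\mu\right)=1$, choose an automorphism of $\mathbb C$ that fixes $e^{2\pi i/\nu}$ and raises $e^{2\pi i/\mu}$ to the $k$-th power. It fixes $\sqrt\mu$, so it carries $A$ to another HI-matrix of Q-type. By Theorem 1(a) the new matrix lies in $\mathcal A(G)$, and its modular data has $ka$ in place of $a$. So every $\mathcal D^{0,P}\mathrm{Hg}_\nu$ is realised. ∎
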